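\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand\E{\mathbb E}
\renewcommand\P{\mathbb P}
\newcommand\Var{\operatorname{Var}}
\newcommand\ga{\alpha}
\newcommand\gd{\delta}
\newcommand\gs{\sigma}
\newcommand\gL{\Lambda}
\newcommand\eps{\varepsilon}
\newcommand\cE{\mathcal E}
\newcommand\hR{\widehat R}
\newcommand\hS{\widehat S}
\newcommand\hU{\widehat U}
\newcommand\dto{\overset{\mathrm d}{\longrightarrow}}

\title{Tracy--Widom Statistics for Large Hidden Words}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hidden pattern matching, subsequences, KPZ equation, Tracy--Widom distribution, Lindeberg method}

\begin{document}

\begin{abstract}
Let $Z$ be the number of occurrences of a pattern of length $m$ as a subsequence of a random text of length $n$. For a pattern that is typical for the source, Janson and Szpankowski proved that $Z$ is asymptotically normal if $m=o(n^{2/5})$. They predicted normality for $m=o(n^{2/3})$ and log-normality for longer patterns. We prove the first prediction and show that the second is false. When $m$ is of order $n^{2/3}$, the limit law is given by the Kardar--Parisi--Zhang equation. In our main result, Theorem~\ref{TTW}, we prove that for $n^{2/3}\ll m\le n^{7/9-\gd}$ the fluctuations of $\ln Z$ are of order $m/n^{2/3}$ and follow the Tracy--Widom distribution. This holds for every memoryless source, with explicit constants that depend only on the size of the alphabet. We also find the typical size of $Z$ for $m\le n^{1-\gd}$, and show that log-normality does hold for patterns drawn from a different source.
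\end{abstract}

\maketitle

\section{Introduction and Motivation}

A pattern $w=w_1\cdots w_m$ is \emph{hidden} in a text $\xi=\xi_1\cdots\xi_n$ if it can be obtained from the text by deleting letters. The basic statistic is the number $Z$ of ways in which this can be done. We let the text come from a memoryless source, and ask for the limiting distribution of $Z$ when the pattern is long and is itself a typical output of the source.

For a fixed pattern, $Z$ is a $U$-statistic and is asymptotically normal \cite{FSV,Hoeffding}. Janson and Szpankowski \cite{JS} began the study of growing patterns. For the pattern $a^m$ they found two regimes: $Z$ is normal for $m=o(n^{1/2})$ and log-normal beyond. For a typical pattern they proved normality when $m=o(n^{2/5})$, and their Conjecture~5.3 predicts the same two regimes, with the transition at $n^{2/3}$. More recently, Jeong and Pernice \cite{JP} viewed $Z$ as the partition function of a directed polymer, and proved a law of large numbers for $\ln Z$ when $m$ is proportional to $n$. We know of no published limit distribution for typical patterns beyond $n^{2/5}$.

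We show that the transition does occur at $n^{2/3}$, but that it leads into the Kardar--Parisi--Zhang (KPZ) universality class. Theorem~\ref{TKPZ} gives normality below the transition and the exact law at it. Theorem~\ref{TTW} shows that above it, up to $m=n^{7/9-\gd}$, the logarithm of the count has the same limit law as the largest eigenvalue of a random Hermitian matrix. For still longer patterns we determine the size of $Z$ (Theorem~\ref{Tlong}), but not its fluctuations. Finally, Theorem~\ref{Tother} confirms the log-normal prediction when the pattern and the text have different sources.

As for methods, it is known that weakly disordered polymers with \emph{independent} weights converge to the KPZ equation \cite{AKQ}. Tracy--Widom limits somewhat beyond that scale were obtained by Krishnan and Quastel \cite{KQ} and by Ransford \cite{Ransford}, using Lindeberg replacement; the idea of replacing whole strips is taken from the latter paper. These results do not apply to hidden words, since the $nm$ weights $\mathbf 1\{\xi_i=w_j\}$ are determined by only $n+m$ letters. We show that this dependence enters the moments only through the cycles of a sparse random graph. Cycles of length two produce the white noise in the KPZ equation, and longer cycles are rare.

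The interest in typical patterns comes from the deletion channel \cite{DSV,JS,JP}. Suppose that a random text is transmitted and that a uniformly chosen set of $m$ letters survives. The joint law of input and output then has density $Z/\E_\xi Z$ with respect to that of two independent words. Thus $\ln(Z/\E_\xi Z)$ is the information density of the channel, and our theorems describe the score that a maximum likelihood decoder gives to a wrong word of a random code.

\section{Main Results}

\subsection{Problem formulation and notation}

The alphabet has $A\ge2$ letters, with probabilities $p_a>0$. The text $\xi$ and the pattern $W$ are independent words of i.i.d.\ letters with this distribution. Put $\varphi(a,b):=p_a^{-1}\mathbf 1\{a=b\}-1$. For words $\xi,w$ of lengths $n\ge m$, define
\begin{equation}\label{R}
R(\xi,w):=\frac{Z}{\binom nm\prod_jp_{w_j}}
=\E_\gs\prod_{j=1}^m\bigl(1+\varphi(\xi_{\gs(j)},w_j)\bigr),
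\end{equation}
where $\gs$ is a uniformly random increasing map $[m]\to[n]$. The denominator is the mean of $Z$ over the text. We write $R=R(\xi,W)$ and
\begin{equation}
\ga:=\frac mn,\qquad T:=(A-1)^2\,\frac{m^3}{n^2}.
\end{equation}

We think of the pattern as drawn first and then held fixed. Accordingly, $X_n\dto X$ \emph{for a typical pattern} means that the conditional law of $X_n$ given $W$ converges weakly, in probability, to the law of $X$.

An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(n^{-C})$ for every $C$. The constants $c,C>0$ may change from line to line and do not depend on $n$ or $m$. We always assume that $n$ is large, and we put $\gL:=\ln^3n$.

\subsection{The KPZ and Tracy--Widom distributions}

Let $u$ solve the stochastic heat equation $\partial_tu=\frac12\partial_x^2u+u\dot{\mathcal W}$ with $u(0,\cdot)=\gd_0$, where $\dot{\mathcal W}$ is space-time white noise. Then $\ln u$ is the narrow wedge solution of the KPZ equation. Put
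\[
H_T:=\ln\bigl(\sqrt{2\pi T}\,u(T,0)\bigr),
\]
so that $\E e^{H_T}=1$. The law of $H_T$ was found in \cite{ACQ,SS}, and by \cite{ACQ},
\begin{equation}\label{acq}
\frac{H_T+T/24}{(T/2)^{1/3}}\dto\mathrm{TW}\qquad\text{as }T\to\infty,
\end{equation}
where $\mathrm{TW}$ has the GUE Tracy--Widom distribution. We also use the tail bounds of Corwin and Ghosal \cite{CG1,CG2}, collected in \cite[Section 2]{CGH}: for every $T_0>0$ there are $c,C$ such that
\begin{equation}\label{tails}
\P\bigl(|H_T+T/24|\ge sT^{1/3}\bigr)\le Ce^{-cs^{3/2}},\qquad T\ge T_0,\ s\ge0.
\end{equation}

\subsection{General results}

Our plan is to cut the text into slabs so short that each changes the count by a factor close to $1$. Lemma~\ref{Lmom} shows that the mixed moments of these factors agree with those of the stochastic heat equation up to an error of about $\ga$. Replacing the slabs one at a time then changes $\ln R$ by about $\ga T$ in all. This is smaller than the fluctuations $T^{1/3}$ precisely when $m\ll n^{7/9}$.

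\begin{theorem}\label{TTW}
Let $\gd>0$. If $m/n^{2/3}\to\infty$ and $m\le n^{7/9-\gd}$, then for a typical pattern,
\[
\frac{\ln R+T/24}{(T/2)^{1/3}}\dto\mathrm{TW}.
\]
\end{theorem}

The second result covers all shorter patterns.

\begin{theorem}\label{TKPZ}
For a typical pattern, the following hold.
\begin{enumerate}
\item[(i)] If $m\to\infty$ and $m=o(n^{2/3})$, then $(R-1)/(\pi T/4)^{1/4}\dto N(0,1)$.
\item[(ii)] If $T\to T_0\in(0,\infty)$, then $\ln R\dto H_{T_0}$.
\end{enumerate}
\end{theorem}

Neither $\mathrm{TW}$ nor $H_{T_0}$ is normal; the upper tail of the latter is at least $e^{-Cs^{3/2}}$ for large $s$ \cite{CG2}. Also, a nonnegative variable can be asymptotically normal only if its logarithm is concentrated. Hence, for $cn^{2/3}\le m\le n^{7/9-\gd}$, the count is neither asymptotically normal nor asymptotically log-normal, under any normalization.

\section{Analysis and Proofs}

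\subsection{Preliminaries and the normal range}

Let $\gs$ be a uniform increasing map $[l]\to[L]$, where $1\le l\le L/2$, and let $b_\rho(s,u):=\P(\operatorname{Bin}(s,\rho)=u)$. For $0=i_0<\dots<i_{r+1}=L+1$, $0=j_0<\dots<j_{r+1}=l+1$ and any $0<\rho<1$,
\begin{equation}\label{pi}
\begin{split}
\pi(\mathbf i,\mathbf j)&:=\P\bigl(\gs(j_s)=i_s\text{ for }1\le s\le r\bigr)\\
&\phantom{:}=\frac{\rho^r}{b_\rho(L,l)}\prod_{s=0}^rb_\rho(i_{s+1}-i_s-1,\,j_{s+1}-j_s-1).
\end{split}
\end{equation}
Take $\rho=l/L$. Then $b_\rho(L,l)\ge cl^{-1/2}$. Moreover, $b_\rho(s,u)\le C(u+1)^{-1/2}$ for all $s$: use the usual bound on the largest binomial probability if $\rho s\ge u/2$, and Chernoff's bound otherwise. Thus
\begin{equation}\label{pibound}
\pi(\mathbf i,\mathbf j)\le C^{r+1}(l/L)^r\sqrt l\,\prod_{s=0}^r(j_{s+1}-j_s)^{-1/2}.
\end{equation}
For a text of length $L$ and a pattern of length $l$, expanding \eqref{R} gives the Hoeffding decomposition
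\begin{equation}\label{hoeff}
R=1+\sum_{r\ge1}V_r,\qquad
V_r:=\sum_{\mathbf i,\mathbf j}\pi(\mathbf i,\mathbf j)\prod_{s=1}^r\varphi(\xi_{i_s},W_{j_s}).
\end{equation}

\begin{lemma}\label{Lsmall}
Let $\gamma:=l^{3/2}/L$. Then $\E V_r^2\le(C\gamma)^r$. For each $d\ge2$ there are $c_d,C_d>0$ such that $\|R-1\|_d\le C_d\gamma^{1/2}$ whenever $\gamma\le c_d$.
\end{lemma}

\begin{proof}
The function $\varphi$ has mean $0$ in each argument, and $\E\varphi^2=A-1$. So the terms in \eqref{hoeff} are orthogonal, and
\[
\E V_r^2=(A-1)^r\sum_{\mathbf i,\mathbf j}\pi(\mathbf i,\mathbf j)^2
\le(A-1)^r\sum_{\mathbf j}\max_{\mathbf i}\pi(\mathbf i,\mathbf j).
\]
One of the $r+1$ gaps in \eqref{pibound} is at least $l/(r+1)$. Summing freely over the others gives the first claim. Since $V_r$ has degree $2r$ in the letters, hypercontractivity \cite[Theorem 10.21]{OD} gives $\|V_r\|_d\le C_d^r\|V_r\|_2$, and the second claim follows.
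\end{proof}

\begin{proof}[Proof of Theorem~\ref{TKPZ}(i)]
Lemma~\ref{Lsmall}, with $(L,l)=(n,m)$, gives $\E(R-1-V_1)^2=O(T)=o(T^{1/2})$. For every sequence of patterns with $m=o(n)$, the standardized $V_1$ is asymptotically normal \cite[Lemma 3.7]{JS}. Furthermore, $\Var(V_1\mid W)/\E V_1^2\to1$ in probability \cite[Theorem 4.3]{JS}. For each $i$, the numbers $\pi(i,j)/\ga$ form a shifted hypergeometric distribution. The local limit theorem and dominated convergence therefore give
\[
\E V_1^2\sim(A-1)\ga^2n\int_0^1\frac{ds}{\sqrt{4\pi ms(1-s)}}=\frac{\sqrt{\pi T}}2.\qedhere
\]
\end{proof}

\subsection{A decomposition}\label{Sdec}

From now on, fix $0<\eps<\gd/10$ and assume $cn^{2/3}\le m\le n^{1-\gd}$. Let $K:=\lceil n^{1+\eps}\ga^3\rceil$. Cut the text at times $0=t_0<\dots<t_K=n$ into $K$ \emph{slabs}, whose lengths $L_k$ differ from $L:=n/K$ by at most $1$. The mean number of pattern letters in a slab is
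\[
\ell:=\ga L\sim n^{-\eps}\ga^{-2}.
\]
Write $b=b_\ga$, and let $g(s,\cdot)$ be the normal density with mean and variance $\ga s$. Let $s,u$ be integers with $\gL^{10}/2\le\ga s\le2\ell$ and $|u-\ga s|\le5\gL\sqrt{\ga s}$, and let $s',u'$ be reals within $3$ of $s,u$. Stirling's formula gives
\begin{equation}\label{llt}
\ln\frac{b(s,u)}{g(s',u')}=O\bigl(\gL^3(\ga s)^{-1/2}\bigr).
\end{equation}
The missing factor $1-\ga$ in the variance contributes $O(\ga\gL^2)$, which is smaller since $\ga^2\ell\le1$.

Extend $W$ to a two-sided i.i.d.\ sequence. For integers $x,y$, let
\[
b_k(x,y):=b(L_k,y-x),\qquad
R_k(x,y):=R(\xi_{t_{k-1}+1}\cdots\xi_{t_k},\,W_{x+1}\cdots W_y),
\]
with $R_k:=1$ where $b_k=0$. Extend both functions to real $x,y$ by rounding to the nearest integer. A \emph{path} is a real sequence $\mathbf x=(x_0,\dots,x_K)$ with $x_0=0$ and $x_K=m$. Splitting an occurrence according to the slabs gives
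\begin{equation}\label{CK}
R=\frac1{b(n,m)}\int\prod_{k=1}^Kb_kR_k\,d\mathbf x,
\end{equation}
where the $k$th factor is evaluated at $(x_{k-1},x_k)$.

We compare this with the equation
\[
\partial_tu=\tfrac\ga2\partial_x^2u-\ga\,\partial_xu+\beta u\dot{\mathcal W},\qquad\beta^2:=(A-1)\ga^2.
\]
Write its fundamental solution across slab $k$ as $g_k(x,y)\hR_k(x,y)$, where $g_k(x,y):=g(L_k,y-x)$. We use the following standard facts \cite{AJRS,ACQ,BC}.
\begin{enumerate}
\item[(C1)] The fields $\hR_k$ are independent, positive and continuous, with mean $1$. Their laws are invariant under all translations of $(x,y)\in\mathbb R^2$. By the semigroup property and scaling, since $\beta^4n/\ga=T$,
\[
\hR:=\frac1{g(n,m)}\int\prod_kg_k\hR_k\,d\mathbf x\overset{\mathrm d}=e^{H_T}.
\]
\item[(C2)] If $B_a$ are independent Brownian bridges of diffusivity $\ga$ from $(0,x_a)$ to $(L_k,y_a)$, then
\[
\E\prod_{a=1}^d\hR_k(x_a,y_a)=\E\exp\Bigl(\beta^2\sum_{a<a'}\int_0^{L_k}\gd_0(B_a-B_{a'})\,dt\Bigr).
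\]
\item[(C3)] The supremum of $|\hR_k-1|$ over a square of side $\sqrt\ell$ has $L^d$ norm $O(n^{-\eps/4})$ for every $d$.
\end{enumerate}
For (C3), note that a slab rescales to unit time with coupling constant $(\beta^4L_k/\ga)^{1/4}=O(n^{-\eps/4})$. The chaos expansion and Kolmogorov's criterion then apply.

The \emph{velocity} in slab $k$ is $v_k:=(x_k-x_{k-1}-\ga L_k)/\sqrt\ell$. A path is \emph{slow} if $|v_k|\le\gL$ for all $k$, and $\cE_*$ denotes the set of slow paths. The next lemma is deterministic, and uses only $\ga\le n^{-\gd}$ and $\ell\ge n^{\gd/2}$. It is an analogue of the logarithmic bound on velocities of minimizers in \cite{KKS}.

\begin{lemma}\label{Lslow}
Let $\mathsf P$ be the law on paths with density proportional to $\prod b_k$, or to $\prod g_k$. Fix $C_0$. Suppose that $0\le f_k(x,y)\le n^{C_0}$, and that $f_k\ge\frac12$ whenever $x,y\in[0,m]$ and $|v_k|\le2\gL$. Then $\cE_*$ has probability at least $1-1/n$ under the law proportional to $\prod f_k\,d\mathsf P$.
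\end{lemma}

\begin{proof}
Bisect the set of slabs repeatedly, which gives at most $2\ln n$ generations of blocks. The mean velocity over all slabs is $0$. Condition on the positions at the ends of the blocks of one generation, and suppose that each block has mean velocity at most $\gL$ in absolute value. These positions then increase from $0$ to $m$.

Inside a block of $r$ slabs, the path is a $\mathsf P$-bridge reweighted by $\prod f_k$. The increments of the bridge are hypergeometric or Gaussian. By Bernstein's inequality, the bridge has all $|v_k|\le2\gL$ with probability at least $\frac12$. Likewise, the probability that the mean velocity of one of the two halves differs from that of the block by more than $\ln n$ is at most $4e^{-cr\ln^2n}$. After reweighting, this becomes at most $8(2n^{C_0})^re^{-cr\ln^2n}\le n^{-3}$.

There are fewer than $n$ blocks to bisect. If none of these events occurs, then $|v_k|\le2\ln^2n\le\gL$ for all $k$.
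\end{proof}

Let $\eta:=n^{-\eps/5}$. Let $U_k$ and $\hU_k$ be $R_kb_k/g_k-1$ and $\hR_k-1$, respectively, truncated to $[-\eta,\eta]$. For $\cE\subseteq\cE_*$, put
\[
S(\cE):=\frac1{g(n,m)}\int_\cE\prod_kg_k(1+U_k)\,d\mathbf x,
\]
and define $\hS(\cE)$ in the same way from $\hU_k$. Then, w.o.p.,
\begin{equation}\label{trunc}
R=(1+o(1))\,S(\cE_*),\qquad\hR=(1+o(1))\,\hS(\cE_*).
\end{equation}
Indeed, Lemma~\ref{Lsmall} applies to a slab with $\gamma\sim n^{-\eps/2}$. So w.o.p.\ $|R_k-1|\le\eta/2$ for all $k$ and all $x,y\in[0,m]$ with $|v_k|\le2\gL$. By \eqref{llt}, the truncation is then inactive on slow paths. Since $\E R_k=1$, all $R_k$ are at most $n^{C+3}$ on $[0,m]^2$ with probability $1-O(n^{-C})$. The first claim now follows from Lemma~\ref{Lslow} and $b(n,m)\sim g(n,m)$.

For the second claim, (C3) gives $|\hR_k-1|\le\eta$ on $[-n^2,n^2]^2$ w.o.p., and we apply Lemma~\ref{Lslow} to the restrictions of the $\hR_k$ to this square. Paths that leave $[-n^2,n^2]$ contribute at most $e^{-n^2}$ to $\E\hR$, while slow paths contribute at least $2^{-K-1}$ to $\hR$ w.o.p.

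\subsection{Mixed moments}

In order to condition on the pattern later, we take two independent texts with the same $W$. On the continuous side we take two independent noises. A \emph{piece} $a$ consists of one of the two copies, a slab $k$, and reals $x_a,y_a$ with $|v_k|\le\gL$. We write $R_a,U_a,\hR_a,\hU_a$ for the corresponding values.

\begin{lemma}\label{Lmom}
For each fixed $d$, uniformly over all choices of $d$ pieces, with repetitions allowed,
\[
\E\prod_{a=1}^dU_a=\E\prod_{a=1}^d\hU_a+O(\ga n^{2\eps/3}).
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{Lsmall} and (C3), truncation changes these expectations by $O(1/n)$. By \eqref{llt}, $b_k/g_k=1+O(\gL^3\ell^{-1/2})$, and $\ell^{-1/2}\sim\ga n^{\eps/2}$. Expanding the products, we see that it suffices to prove the estimate with $R_a$ and $\hR_a$ in place of $U_a$ and $\hU_a$.

\emph{Step 1: a random graph.}
Write each $R_a$ as in \eqref{R}, with independent uniform increasing maps $\gs_a$ from the pattern positions of the piece into its slab. Let $\Gamma$ be the bipartite multigraph on text positions and pattern positions that has an edge $(\gs_a(j),j)$ for every $a$ and $j$. The two texts have separate vertices.

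Given $\Gamma$, the product of the factors $1+\varphi$ vanishes unless all letters in each component are equal. A component with $v$ vertices and $e$ edges therefore has expected weight $\sum_zp_z^{v-e}$, where $z$ runs over the alphabet. This is $1$ for a tree and $A$ when $e=v$. Hence $\E\prod R_a=\E\,\omega(\Gamma)$, where $\omega(\Gamma)$ is the product of these weights.

Let $\kappa$ be the sum of $e-v+1$ over the components, and let $N$ be the number of pairs of parallel edges. Then $\omega(\Gamma)\le C^\kappa$ and $N\le d\kappa$. For a uniform alphabet of any fixed size $Q$ the weight is exactly $Q^\kappa$, and the law of $\Gamma$ does not depend on the alphabet. So Lemma~\ref{Lsmall} and H\"older's inequality give
\begin{equation}\label{expmom}
\E Q^\kappa\le2\qquad\text{for every fixed $Q$ and large $n$.}
\end{equation}

\emph{Step 2: rare events.}
We claim that each of the following has probability at most $\ga\gL^C$.
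\begin{enumerate}
\item[(a)] $\Gamma$ has a cycle of length at least $6$.
\item[(b)] $\Gamma$ has a cycle of length $4$.
\item[(c)] Some component contains two distinct parallel pairs.
\item[(d)] Two distinct parallel pairs in one slab of one text are within time $\gL^{10}/\ga$ of each other, or a parallel pair is within this time of an end of its slab.
\item[(e)] For some piece and some interval of $s\ge\gL^{10}/\ga$ positions in its slab, the number of its edges ending there differs from $\ga s$ by more than $4\gL\sqrt{\ga s}$.
\end{enumerate}
Event (e) is handled by Bernstein's inequality. For the others, we use \eqref{pibound} with $r=1$, which gives
\begin{equation}\label{one}
\sum_j\max_i\P(\gs_a(j)=i)\le C\ga\sqrt\ell.
\end{equation}

For (b), adjacent edges of the cycle belong to different pieces. The four edges cannot belong to just two pieces, since both maps are increasing. So some piece $a$ supplies exactly one edge, say $(i',j')$. Given $j'$ and the pieces of the other three edges, these edges are determined. They exist only if the other edge at $j'$ ends in the range of another prescribed map, which has probability at most $2\ga$. Since $\gs_a$ is independent of all this, \eqref{one} bounds the probability of (b) by $C\ga^2\sqrt\ell\le C\ga$.

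Next divide each slab into \emph{cells} of length between $1/\ga$ and $2/\ga$, and condition on the cell in which each edge ends. W.o.p.\ no cell receives more than $\gL$ edges, and we assume this. The images of the maps in the cells are now independent uniform subsets. Thus $h$ prescribed edges end at prescribed positions with probability at most $(\ga\gL)^h$. Say that two edges \emph{collide} if they have the same text end; this requires a common cell. Summing over the common positions, we see that one pair, two distinct pairs, and three disjoint pairs collide with probability at most $\ga\gL^C$, $\ga^2\gL^C$ and $\ga^3\gL^C$, respectively.

A cycle as in (a) contains three disjoint colliding pairs, joined in succession at pattern positions. There are at most $\ell\gL^C$ possible choices, so (a) has probability at most $\ell\ga^3\gL^C\le\ga\gL^C$.

Call two edges a \emph{candidate} if they have the same pattern end and the same cell. By \eqref{one}, the expected number of candidates is $O(\sqrt\ell)$. Event (c) requires a colliding candidate and another colliding pair with an edge at the same pattern position. The first alternative in (d) requires a colliding candidate and another colliding pair within $\gL^{10}+2$ cells. In both cases there are at most $\gL^C$ choices for the second pair, so the probability is at most $\sqrt\ell\,\ga^2\gL^C\le\ga\gL^C$. The second alternative in (d) requires one of at most $\gL^C$ pairs to collide. This proves the claim.

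\emph{Step 3: from sums to integrals.}
A \emph{configuration} is a finite set of points $(i,j)$, each labelled by a pair of pieces from the same slab and text. It is \emph{present} if both pieces have the edge $(i,j)$ at each point. Call it \emph{regular} if, in each slab of each text,
\begin{itemize}
\item its times are at least $\gL^{10}/\ga$ apart, and at least this far from the ends of the slab;
\item each piece, between consecutive points labelled by it (its two endpoints included), advances in time $s$ by an amount within $4\gL\sqrt{\ga s}$ of $\ga s$.
\end{itemize}
Outside (a)--(c), each component of $\Gamma$ is a tree with at most one doubled edge. Then $\omega(\Gamma)=A^N$, which is the sum of $(A-1)^{|\mathcal C|}$ over all present configurations $\mathcal C$. Outside (d) and (e), all of these are regular. By \eqref{expmom} and H\"older's inequality with a large exponent,
\begin{equation}\label{regsum}
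\E\prod_aR_a=\sum_{\mathcal C\text{ regular}}(A-1)^{|\mathcal C|}\,\P(\mathcal C\text{ is present})+O(\ga n^{\eps/2}).
\end{equation}
This sum factorizes over slabs and texts, and so does $\E\prod\hR_a$. We may therefore consider a single slab, say $[0,L]$.

By \eqref{pi} with $\rho=\ga$, the term of a configuration with $r$ points is $\beta^{2r}$ times a product over the pieces. Each piece contributes a product of kernels $b$ along its points, divided by $b(L,y_a-x_a)$, with the endpoints rounded. Expanding the exponential in (C2) gives the same expression for $\E\prod\hR_a$, with $g$ in place of $b$ and an integral over real configurations in place of the sum.

Let $\tau_1<\dots<\tau_r$ be the times of a real configuration. Let $\Delta_0,\dots,\Delta_r$ be the gaps into which they divide $[0,L]$, and let $\Delta$ be the smallest gap. Given the bridges up to time $\tau_{s-1}$, where $\tau_0=0$, the difference of two of them at time $\tau_s$ is Gaussian with variance $2\ga\Delta_{s-1}(L-\tau_s)/(L-\tau_{s-1})$. Hence the continuous integrand, integrated over positions and summed over labels, is at most
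\begin{equation}\label{dens}
(C\ga^{3/2})^r\sqrt L\,\prod_{s=0}^r\Delta_s^{-1/2}.
\end{equation}

If a real configuration rounds to a regular one, then by \eqref{llt} the ratio of the discrete term to the continuous integrand is $1+O(C^r\gL^3(\ga\Delta)^{-1/2})$. If it fails to do so because of a short gap, then $\ga\Delta\le2\gL^{10}$. Both errors are bounded by integrating \eqref{dens} against $C^{r+1}\min\{1,\gL^5(\ga\Delta)^{-1/2}\}$. The largest gap is at least $L/(r+1)$, and
\[
\int_0^Lt^{-1/2}\min\{1,\gL^5(\ga t)^{-1/2}\}\,dt\le\gL^6\ell^{-1/2}\sqrt L.
\]
So these errors add up to at most
\[
C\gL^6\ell^{-1/2}\sum_{r\ge0}(C\ga^{3/2}\sqrt L)^r=O(\ga n^{2\eps/3}),
\]
because $\ga^{3/2}\sqrt L\sim n^{-\eps/2}$.

The remaining real configurations force one of the bridges to deviate by more than $3\gL\sqrt{\ga s}$ from $\ga s$ over some time $s\ge\gL^{10}/(2\ga)$. This has probability $O(e^{-c\gL^2})$, and the exponential in (C2) is bounded in $L^2$ by \eqref{dens}. Their contribution is therefore $O(1/n)$. Together with \eqref{regsum}, this proves the lemma.
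\end{proof}

\subsection{The replacement method}

All slabs use the same pattern, so they are not independent. We deal with this by restricting the paths. A \emph{tube} is a set of the form
\[
\cE=\{\mathbf x\in\cE_*:x_k-\ga t_k\in J_k\text{ for all }k\},
\]
where the $J_k$ are intervals of length at most $\ell/4$ and $J_0=J_K=\{0\}$. In a nonempty tube, the range allowed for $x_k$ lies at least $\ell/3$ above that for $x_{k-1}$. Consequently:
\begin{equation}\label{indep}
\text{\parbox{0.8\textwidth}{the restrictions to the tube of the $U_j$ with $j<k$ are jointly independent of those of the $U_j$ with $j>k$.}}
\end{equation}
This holds for the two texts together. Below, primes refer to the second copy, and $r:=\lceil5/\eps\rceil$.

\begin{lemma}\label{Lrep}
Let $\cE$ be a tube of positive measure, and let $0<\theta\le1$.
\begin{enumerate}
\item[(i)] If all partial derivatives of $F\colon\mathbb R^2\to\mathbb R$ of orders $1,\dots,r+1$ are bounded by $C\theta$, then
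\[
\bigl|\E F(\ln S(\cE),\ln S'(\cE))-\E F(\ln\hS(\cE),\ln\hS'(\cE))\bigr|\le\theta K\ga n^\eps.
\]
\item[(ii)] $\E S(\cE)^\theta\le\exp(\theta K\ga n^\eps)\,\E\hS(\cE)^\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S_k$ be defined as $S(\cE)$, using $U_j$ for $j\le k$ and $\hU_j$ for $j>k$. The noises are taken independent of all letters. We compare $S_k$ with $S_{k-1}$.

Let $B:=\{k-r,\dots,k\}$, with $U_j:=0$ for $j\le0$. Let $S^\circ$ be obtained from $S_k$ by setting $U_j=0$ for $j\in B$, and let $\langle\cdot\rangle$ denote the average for the corresponding probability measure on $\cE$. Both $S_k$ and $S_{k-1}$ have the form
\[
S^\circ\Bigl\langle\prod_{j\in B}(1+u_j)\Bigr\rangle,\qquad|u_j|\le\eta,
\]
and they differ only in whether $u_k$ is $U_k$ or $\hU_k$. The same holds for the second copy.

Replace each $u_j$ by $su_j$, and expand $F$ in $s$ to order $r$. At $s=1$ the remainder is $O(\theta\eta^{r+1})=O(\theta/n)$. Apart from the constant term, the Taylor polynomial is a sum of boundedly many expressions
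\[
\gamma\int\prod_{a=1}^du_a\,d\nu,\qquad1\le d\le r.
\]
Here the pieces $a$ lie in specified slabs of $B$, $\nu$ is a probability measure on their endpoints, and $|\gamma|\le C\theta$. Both $\gamma$ and $\nu$ are determined by the slabs outside $B$.

Expressions with no piece in slab $k$ are the same for $S_k$ and $S_{k-1}$. Any other expression has no piece in some slab $k'\in B\setminus\{k\}$, since $d<|B|$. By \eqref{indep}, the factors from slabs after $k'$ are independent of $\gamma$, $\nu$ and the factors from slabs before $k'$. Their mean is $\E(\Pi\,\Pi_k)$ for $S_k$ and $\E\Pi\,\E\widehat\Pi_k$ for $S_{k-1}$. Here $\Pi$ is the product over the slabs strictly between $k'$ and $k$, and $\Pi_k$ is the product over slab $k$. By Lemma~\ref{Lmom} and the independence of the continuous slabs, both means equal $\E\widehat\Pi\,\E\widehat\Pi_k+O(\ga n^{2\eps/3})$. So one replacement costs $O(\theta\ga n^{2\eps/3})$, and (i) follows.

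For (ii), take $F=e^{\theta x}$. The coefficients and the remainder now carry an additional factor $(S^\circ)^\theta\le CS_{k-1}^\theta$. The same argument gives $\E S_k^\theta\le(1+\theta\ga n^\eps)\E S_{k-1}^\theta$.
\end{proof}

\subsection{Paths that leave the central tube}

We cover $\cE_*$ by tubes and use fractional moments, as in \cite{CV}. Let $D:=\ell/10$ and $y_k:=x_k-\ga t_k$. Start with $k_0=z_0=0$. Given $k_{s-1}$ and $z_{s-1}$, let $k_s$ be the first $k\in(k_{s-1},K)$ with $|y_k-z_{s-1}|\ge D$, and let $z_s:=z_{s-1}\pm D$ be the level crossed.

The slow paths with given crossing data $(k_s,z_s)_{1\le s\le j}$ lie in a tube. Namely, $|y_{k_s}-z_s|\le\gL\sqrt\ell$, and $|y_k-z_s|<D$ for $k_s<k<k_{s+1}$, where $k_{j+1}:=K$. The case $j=0$ gives the \emph{central tube} $\cE_0$. We put $\cE_1:=\cE_*\setminus\cE_0$.

\begin{lemma}\label{Ltube}
For the tube $\cE$ with crossing data $(k_s,z_s)_{1\le s\le j}$ and $0<\theta\le1$, both $\E S(\cE)^\theta$ and $\E\hS(\cE)^\theta$ are at most
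\[
C\exp\Bigl(-\frac{\theta T}{24}+C\theta^3T+\theta K\ga n^\eps-\sum_{s=1}^j\frac{c\,\theta\ell}{k_s-k_{s-1}}\Bigr).
\]
\end{lemma}

\begin{proof}
We may assume that $\cE$ has positive measure. By Lemma~\ref{Lrep}(ii), it suffices to bound $\E\hS(\cE)^\theta$ without the term $\theta K\ga n^\eps$.

First we undo the truncation, one slab at a time. We have $|a^\theta-b^\theta|\le2|a-b|$ for $a\ge\frac12$ and $b\ge0$. So for any probability average $\langle\cdot\rangle$ independent of slab $k$, (C3) gives
\[
\E\langle1+\hU_k\rangle^\theta\le(1+n^{-2})\,\E\langle\hR_k\rangle^\theta.
\]
Hence $\E\hS(\cE)^\theta\le2\,\E\hR(\cE)^\theta$, where $\hR(\cE)$ is the integral in (C1) restricted to $\cE$.

Let $h$ be the piecewise linear function through the points $(t_{k_s},z_s)$, $0\le s\le j$, and $(n,0)$. Let $h_k:=h(t_k)-h(t_{k-1})$, and put
\[
I:=\sum_k\frac{h_k^2}{\ga L_k},\qquad
X(\mathbf x):=\sum_k\frac{h_k(y_k-y_{k-1})}{\ga L_k}.
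\]
On each linear stretch, the increment of $h$ is a multiple of $D$. For $\mathbf x\in\cE$, it differs from the increment of $y$ by at most $2\gL\sqrt\ell\le D/4$. Thus $X\ge\frac34I$ on $\cE$, and
\[
\hR(\cE)\le e^{-I/4}\,\frac1{g(n,m)}\int e^{X-I/2}\prod_kg_k\hR_k\,d\mathbf x.
\]
Completing the square and substituting $x_k\mapsto x_k+h(t_k)$ removes the factor $e^{X-I/2}$ and translates each $\hR_k$. By (C1), the right side therefore has the law of $e^{-I/4}e^{H_T}$. Finally, $I\ge c\ell\sum_s(k_s-k_{s-1})^{-1}$, and \eqref{tails} gives $\E e^{\theta H_T}\le C\exp(-\theta T/24+C\theta^3T)$.
\end{proof}

\subsection{Proofs of Theorems~\ref{TTW} and \ref{TKPZ}(ii)}

Assume $cn^{2/3}\le m\le n^{7/9-\gd}$; for Theorem~\ref{TKPZ}(ii) we may take $\gd=1/10$. Let $\theta:=(1+T)^{-1/3}$. Since $\ga T^{2/3}\le Cn^{-3\gd}$ and $K\le Cn^\eps T$, we have
\begin{equation}\label{scales}
\theta K\ga n^\eps\le n^{-\gd},\qquad\theta\ell/K\ge n^{5\gd}.
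\end{equation}
There are at most $(2K)^j$ sets of crossing data of length $j$. By Lemma~\ref{Ltube} and the subadditivity of $x^\theta$,
\[
\E S(\cE_1)^\theta\le Ce^{-\theta T/24}\sum_{j\ge1}(2K)^je^{-cjn^{5\gd}}\le\exp(-\theta T/24-2n^\gd),
\]
and the same holds for $\hS$. So w.o.p.
\begin{equation}\label{outer}
S(\cE_1),\ \hS(\cE_1)\le\exp(-T/24-n^\gd/\theta).
\end{equation}
Combining this with \eqref{trunc} and the lower tail in \eqref{tails}, we obtain
\begin{equation}\label{central}
\ln\hS(\cE_0)=\ln\hR+o(1)\qquad\text{w.o.p.}
\end{equation}

Let $Y:=\theta(\ln S(\cE_0)+T/24)$, and define $Y'$, $\widehat Y$ and $\widehat Y'$ similarly. The last two are independent. By \eqref{central} and (C1), they converge in law to the limit $Y_\infty$ of $\theta(H_T+T/24)$. This limit is $2^{-1/3}\mathrm{TW}$ by \eqref{acq} if $T\to\infty$, and $(1+T_0)^{-1/3}(H_{T_0}+T_0/24)$ if $T\to T_0$.

Let $f$ be smooth with compact support. Lemma~\ref{Lrep}(i) and \eqref{scales} give
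\[
\E f(Y)\to\E f(Y_\infty),\qquad\E\bigl[f(Y)f(Y')\bigr]\to\bigl(\E f(Y_\infty)\bigr)^2.
\]
Given $W$, the variables $Y$ and $Y'$ are i.i.d. Hence $\E(f(Y)\mid W)\to\E f(Y_\infty)$ in $L^2$, and thus $Y\dto Y_\infty$ for a typical pattern.

In particular $Y$ is tight. Then \eqref{outer} and \eqref{trunc} show that $\ln R=\ln S(\cE_0)+o_{\mathrm p}(1)$. This proves both theorems.\qed

\section{Two Further Cases}

The same lemmas give information on longer patterns, and on patterns from another source.

\subsection{Longer patterns}

\begin{theorem}\label{Tlong}
Let $\gd,\zeta>0$. If $n^{2/3}\le m\le n^{1-\gd}$, then
\[
\ln R=-\frac{(A-1)^2}{24}\,\frac{m^3}{n^2}+O_{\mathrm p}\Bigl(\frac m{n^{2/3}}+\frac{m^4}{n^{3-\zeta}}\Bigr).
\]
\end{theorem}

\begin{proof}
We may assume $\zeta<\gd$. The error term is of order $T^{1/3}+n^\zeta\ga T$.

For the upper bound, take $\eps<\zeta/10$ and $\theta:=\max\{\ga^{1/2},(1+T)^{-1/3}\}$. Let $\lambda:=\ln^2n/(c\theta\ell)$, with $c$ as in Lemma~\ref{Ltube}. Then $c\theta\ell/k+\lambda k\ge2\ln n$ for all $k\ge1$. Summing over all crossing data, we get
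\[
\sum\exp\Bigl(-\sum_s\frac{c\,\theta\ell}{k_s-k_{s-1}}\Bigr)
\le e^{\lambda K}\sum_{j\ge0}(2K)^jn^{-2j}\le2e^{\lambda K}.
\]
Lemma~\ref{Ltube}, Markov's inequality and \eqref{trunc} now give
\[
\ln R\le-T/24+C\theta^2T+K\ga n^\eps+\lambda K/\theta+O_{\mathrm p}(1/\theta).
\]
Each of the last four terms is of the required order.

For the lower bound, Theorems~\ref{TTW} and \ref{TKPZ} cover $m\le n^{7/9-\zeta/5}$. Otherwise, cut the text into $M$ nearly equal blocks of length $n_i\asymp\ga^{-9/2}n^{-\zeta}$, and the pattern into blocks of length $m_i=\ga n_i+O(1)$. Each pair of blocks is in the range of Theorem~\ref{TTW}, with a smaller $\gd$ and with parameter $T_i\asymp\ga^{-3/2}n^{-\zeta}$. Also $n_i\ge n^\gd$, so the meaning of ``w.o.p.''\ is unchanged. Let $R^{(i)}$ be the normalized count for the $i$th pair, and $S^{(i)}$ the corresponding $S(\cE_0)$. By concatenating occurrences and using \eqref{trunc}, we get w.o.p.
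\[
\ln R\ge\sum_i\ln R^{(i)}-CM\ln n\ge\sum_i\ln S^{(i)}-CM\ln n.
\]

In one block, apply Lemma~\ref{Lrep}(i) to $F(x)=\ln(1+e^{-\theta(x+T_i/24)})$, with $\theta=(1+T_i)^{-1/3}$. On the continuous side the expectation is $O(1)$. This follows from \eqref{central}, \eqref{tails} and the deterministic bound $\hS(\cE_0)\ge2^{-K-1}$, which holds because $D^2/m\to\infty$ by \eqref{scales}; here all quantities refer to the block. Hence the negative part of $\ln S^{(i)}+T_i/24$ has mean $O(T_i^{1/3})$. Since $\sum T_i=T+O(\ga T)$ and $M(T_i^{1/3}+\ln n)=O(n^\zeta\ga T)$, the lower bound follows.
\end{proof}

\subsection{A pattern from another source}

Now let the letters of $W$ be i.i.d.\ with probabilities $(q_a)\ne(p_a)$, and put $\chi^2:=\sum_a(q_a-p_a)^2/p_a$. Normality for $m=o(n^{1/2})$ is \cite[Theorem 2.7]{JS}. Beyond that range, the log-normal prediction is correct.

\begin{theorem}\label{Tother}
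If $n^{1/2}\le m\le n^{1-\gd}$, then there are numbers $a_n(W)$ such that, for a typical pattern from this source,
\[
\frac{\ln Z-a_n(W)}{\chi m/\sqrt n}\dto N(0,1).
\]
\end{theorem}

\begin{proof}
Use the notation of Section~\ref{Sdec} with shorter slabs, $K:=\lceil n^{1+\eps}\ga^2\rceil$. Thus $\ga^2L\sim n^{-\eps}$ and $\ell\ge n^{\gd/2}$. We fix $W$ and take all norms over the text. For any pattern, the terms in \eqref{hoeff} satisfy $\|V_r\|_2^2\le(Cl^2/L)^r$ \cite[Lemma 3.2]{JS}. By hypercontractivity, $\|R_k-1\|_d=O(n^{-\eps/2})$ whenever $|v_k|\le2\gL$.

Let $U_k$ now be $R_k-1$ truncated to $[-\eta,\eta]$, and let $S$ be the right side of \eqref{CK} restricted to $\cE_*$, with $1+U_k$ in place of $R_k$. As before, Lemma~\ref{Lslow} gives $R=(1+o(1))S$ w.o.p.

Put $\psi(a):=q_a/p_a-1$, and let $Y_k:=\ga\sum_i\psi(\xi_i)$, summed over slab $k$. In the term $V_1$ of $R_k(x,y)$, the letter $\xi_i$ contributes $(1+o(1))\ga$ times an average of $\varphi(\xi_i,W_j)$ over $j$. For all but $o(L)$ values of $i$, the hypergeometric weights in this average are $O(\ell^{-1/4})$. By Hoeffding's inequality, for all $W$ outside a set of probability $o(1)$, all these averages equal $\psi(\xi_i)+o(1)$. For such $W$ we have $\|U_k-Y_k\|_2=o(n^{-\eps/2})$, uniformly over the pairs $(x,y)$ used by slow paths.

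As a function of the letters in slab $k$, $\ln S$ equals a constant plus $\ln(1+\langle U_k\rangle)$. The average is taken with respect to a probability measure that does not depend on these letters. Thus the conditional variance of $\ln S-Y_k$, given the other slabs, is $o(\ga^2L)$. The Efron--Stein inequality yields
\[
\Var\Bigl(\ln S-\sum_kY_k\Bigm|W\Bigr)=o(\ga^2n).
\]
Finally, $\sum_kY_k=\ga\sum_{i=1}^n\psi(\xi_i)$ is asymptotically normal with variance $\chi^2\ga^2n$.
\end{proof}

\section{Concluding Remarks}

The fluctuations for a typical pattern with $m\ge n^{7/9}$ remain open. At that length the error $\ga T$ reaches $T^{1/3}$, so one should expect the centering $-T/24$ to need a correction. We do not expect the limit law to change there.

The following heuristic suggests a second transition. The strength of the effective noise is an average over about $T/\ga$ low Fourier modes of the text, so it has relative fluctuations of order $(\ga/T)^{1/2}$. Through the term $-T/24$, these should add a Gaussian term of order $(\ga T)^{1/2}\asymp m^2/n^{3/2}$ to $\ln R$. This overtakes $T^{1/3}$ at $m=n^{5/6}$.

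\begin{conjecture}
For a typical pattern, Theorem~\ref{TTW} holds with a suitable centering whenever $n^{2/3}\ll m\ll n^{5/6}$. For $n^{5/6}\ll m\ll n$, the count is asymptotically log-normal, and $\ln Z$ has fluctuations of order $m^2/n^{3/2}$.
\end{conjecture}

\end{document}
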